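\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Smooth Structures from Kasparov's Fundamental Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cond}{Condition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
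\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\ip}[2]{\langle#1\mathbin{|}#2\rangle}
\newcommand{\pt}[2]{(#1\mathbin{|}#2)}

\begin{document}

\maketitle

\begin{abstract}
We show that a closed topological manifold can be smoothed if and only
if it has a Lipschitz structure and a measurable Riemannian metric
whose Hodge--de~Rham operator defines Kasparov's fundamental class. All
that is required is the compactness of finitely many commutators. The
same requirement forces any compact Ahlfors regular Dirichlet space
with a Poincar\'e inequality to be a smoothable manifold. We deduce
that a Lipschitz manifold with an essentially selfadjoint Dirac
operator is smoothable, in line with a proposal of Sullivan. The main
step is a rigidity theorem for spaces whose Riesz transforms are
skewadjoint modulo compact operators.
\end{abstract}

\tableofcontents

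\parskip=6pt
\parindent=0pt

\section{Introduction}
\label{sec:intro}

A spectral triple is meant to carry the whole geometry of a manifold,
its differentiable structure included. Connes' reconstruction theorem
\cite{ConnesRecon} bears this out, under regularity and finiteness
hypotheses that involve all powers of the Dirac operator. Lord, Rennie
and V\'arilly~\cite{LRV} adapted those hypotheses to the
Hodge--de~Rham operator $\D=\dd+\dd^*$, in order to describe Riemannian
manifolds without spinors. Their account turns on the right action of
the Clifford algebra on forms. This action commutes with
$F=\D(1+\D^2)^{-1/2}$ modulo compact operators, and so yields
Kasparov's fundamental class~\cite{Kasparov}. Poincar\'e duality is
expressed through that class, and Dirac operators are recovered from it.

The operator $\dd+\dd^*$ itself needs no differentiable structure.
Teleman~\cite{Teleman} and Hilsum~\cite{Hilsum} showed that it defines
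a spectral triple on every closed Lipschitz manifold, and
Sullivan~\cite{Sullivan79} that every topological manifold of dimension
other than four has a Lipschitz structure. Many of these manifolds
cannot be smoothed. One may therefore ask which part of the Riemannian
picture is responsible for smoothness. Our answer is that the
fundamental class is enough. We prove that:
\begin{enumerate}
\item[(A)]
a closed topological manifold, of any dimension, is smoothable if and
only if the Hodge--de~Rham operator of some Lipschitz structure and
measurable metric defines a fundamental class;
\item[(B)]
the space need not be assumed to be a manifold: a compact Ahlfors
regular Dirichlet space with a Poincar\'e inequality and a fundamental
class has integer dimension, and is homeomorphic to a closed smooth
manifold;
\item[(C)]
a closed Lipschitz manifold is smoothable if it has a cotangent
structure with an essentially selfadjoint Dirac operator.
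\end{enumerate}
In (A) and (B), no derivative of the metric or of any frame is assumed
to exist.

All three statements come from a theorem about functions and one-forms.
Write $|\dd f|^2=\sum_a|\del_af|^2$ with measurable vector fields
$\del_a$, and form the Riesz transforms $R_a=\del_a\Delta^{-1/2}$. One
corner of Kasparov's commutators is $R_a+R_a^*$. We show that if these
operators are compact, or just small in essential norm, then the space
is a smoothable manifold. Testing $R_a+R_a^*$ on functions with distant
supports shows that the $\del_a$ lose their divergence at small scales.
In a blow-up limit they then commute with the Laplacian and generate a
transitive group of isometries, and this makes the limit Euclidean.

The closest earlier work is that of Sullivan. In \cite{Sullivan95} he
introduced cotangent structures on Lipschitz manifolds, and showed that
a smoothing exists when a certain local degree is everywhere one. In
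\cite{Sullivan99} he proposed that the presence of a Dirac operator
should be what distinguishes smooth from Lipschitz manifolds;
statement~(C) is one precise reading of that proposal. Heinonen and
Sullivan~\cite{HeinonenS} carried the local degree over to metric
spaces. Heinonen and Keith~\cite{HeinonenK} characterised smoothability
by a Sobolev condition on the frames of a cotangent structure. These
results concern frames with bounded exterior derivative, on spaces
already known to be homology manifolds. For hypersurfaces in Euclidean
space, the principle that nearly symmetric singular integrals detect
flatness is familiar from the work of Semmes~\cite{Semmes} and of
Hofmann, Mitrea and Taylor~\cite{HMT}.

Several tools are borrowed. Connes~\cite{ConnesRecon} also obtains a
manifold by exponentiating derivations. The application of the
Montgomery--Zippin theorem to a limit space goes back to
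Gromov~\cite{Gromov}. The last step uses the intrinsic Reifenberg
theorem of Cheeger and Colding~\cite{CheegerC}.

Our algebras of functions are commutative. Statement~(B) does not
contain Connes' theorem or \'Ca\'ci\'c's extension of it~\cite{Cacic}:
we drop regularity and orientability, but we assume volume bounds and a
Poincar\'e inequality, which they do not. In dimension four, we do not
show that the smoothing in~(A) is compatible with the given Lipschitz
structure.

Section~\ref{sec:spaces} introduces the spaces, states our two
conditions, and extracts the Riesz transforms from the fundamental
class. In Section~\ref{sec:limits} we follow the Riesz transforms
through a blow-up. Section~\ref{sec:manifold} identifies the limit, and
uses it to build a Reifenberg flat metric on the original space. The
main theorems are stated and proved in Section~\ref{sec:main}. An
appendix collects what we need about convergence in varying $L^2$
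spaces.

These conventions are in force throughout.
\vspace{-6pt}
\begin{itemize}
\setlength{\itemsep}{0pt}
\item
Manifolds are connected and of positive dimension. \emph{Smoothable}
means homeomorphic to a smooth manifold.
\item
Round brackets $\pt{\cdot}{\cdot}$ denote pointwise inner products, and
angle brackets $\ip{\cdot}{\cdot}$ their integrals. Both are linear in
the second entry. An unadorned norm is an $L^2$ norm or an operator
norm, and $\|\cdot\|_\ess$ is the distance to the compact operators.
\item
Functions are real unless otherwise indicated; real operators are
complexified when needed.
\item
The letter $C$ stands for a positive constant, which may change from
line to line and depends only on the numbers $Q$ and $\kappa$ of
Condition~\ref{cn:dim}.
\end{itemize}

\section{Measurable Riemannian spaces and Riesz transforms}
\label{sec:spaces}

\subsection{Dirichlet forms and dimension}

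\begin{defn}
\label{df:space}
A \emph{measurable Riemannian space} consists of a compact connected
metrisable space $X$ with more than one point, a finite Borel measure
$\mu$ of full support, a measurable field $T^*X$ of Euclidean spaces of
bounded dimension, and a closed operator
$\dd\colon\F\subset L^2(X)\to L^2(T^*X)$, such that:
\begin{enumerate}
\item[(a)]
$f\mapsto\|\dd f\|^2$ is a regular, strongly local Dirichlet form with
domain~$\F$, and $\dd(fg)=f\,\dd g+g\,\dd f$ for bounded $f,g\in\F$;
\item[(b)]
Connes' distance
$\rho(x,y):=\sup\{f(x)-f(y):f\in\F\cap C(X),\ |\dd f|\le1\}$
is a metric defining the topology of~$X$.
\end{enumerate}
We put $\Delta:=\dd^*\dd$, $S:=\Delta^{1/2}$ and $P_t:=e^{-t\Delta}$.
\end{defn}

By the Leibniz rule, the energy measure of $f$ is $|\dd f|^2\mu$, so
the usual locality and truncation properties hold for~$\dd$. The metric
$\rho$ is geodesic, and each function $\rho(x,\cdot)$ lies in $\F$ with
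$|\dd\rho(x,\cdot)|\le1$ \cite{SturmI,SturmGeom}. Also $P_t1=1$, and
$\|Sf\|=\|\dd f\|$ for $f\in\F=\Dom S$.

\begin{cond}[Dimension]
\label{cn:dim}
There are real numbers $Q>0$ and $\kappa\ge1$ such that, for every ball
$B=B(x,r)$ with $r\le2\diam X$ and every $f\in\F$ with mean value $f_B$
on~$B$,
$$
\kappa^{-1}r^Q\le\mu(B)\le\kappa r^Q,\qquad
\int_B|f-f_B|^2\,d\mu\le\kappa r^2\int_{B(x,\kappa r)}|\dd f|^2\,d\mu.
$$
\end{cond}

\begin{eg}
\label{eg:lip}
A \emph{measurable metric} on a closed Lipschitz $n$-manifold is a
measurable Riemannian metric which is locally comparable to the
Euclidean one in Lipschitz charts. With the Riemannian measure and
$\F=W^{1,2}$ we get a measurable Riemannian space. It satisfies
Condition~\ref{cn:dim} with $Q=n$, since $\rho$ is locally comparable
to the distance in a chart. Compact orbifolds, compact manifolds with
boundary, and Heisenberg nilmanifolds with their horizontal gradient
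also satisfy the condition.
\end{eg}

The dilation factor in the Poincar\'e inequality is immaterial in a
doubling geodesic space. By Sturm's theorem~\cite{SturmIII},
Condition~\ref{cn:dim} implies that $P_t$ has a continuous kernel
$p_t$, and that for $0<t\le(\diam X)^2$,
\begin{gather}
C^{-1}t^{-Q/2}e^{-C\rho(x,y)^2/t}\le p_t(x,y)
\le C\,t^{-Q/2}e^{-\rho(x,y)^2/Ct},
\label{eq:gauss}\\
|p_t(x,y)-p_t(x',y)|\le
C\Bigl(\frac{\rho(x,x')}{\sqrt t}\Bigr)^{\alpha}
t^{-Q/2}e^{-\rho(x,y)^2/Ct}\quad\text{if }\rho(x,x')\le\sqrt t .
\label{eq:holder}
\end{gather}
Here $\alpha>0$ depends only on $Q$ and~$\kappa$. For the same $t$, the
spectral theorem and \eqref{eq:gauss} give
$|\del p_t/\del t|\le Ct^{-1-Q/2}$ and
\begin{equation}
\|f-P_tf\|\le\sqrt t\,\|Sf\|,\qquad
\|P_t\|_{L^1\to L^2}=\|P_t\|_{L^2\to L^\infty}\le C\,t^{-Q/4}.
\label{eq:nash}
\end{equation}
For larger $t$ we have $p_t\le C(\diam X)^{-Q}$. Each $P_t$ is
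Hilbert--Schmidt, so $S$ has compact resolvent.

For $r>0$, let $X^{(r)}$ be the space obtained on replacing $\mu$ by
$r^{-Q}\mu$ and $\dd$ by $r\dd$. Its distance is $\rho/r$, its heat
kernel is $r^Qp_{r^2t}$, and it satisfies Condition~\ref{cn:dim} with
the same constants.

\subsection{Frames and Riesz transforms}

\begin{defn}
A \emph{frame} for a measurable field of inner product spaces is a
finite family of measurable sections $v_j$ such that
$\sum_j|\pt{v_j}{v}|^2=|v|^2$ for all vectors $v$ in almost every
fibre. Given a frame $\theta_1,\dots,\theta_N$ for $T^*X$, we put
$\del_af:=\pt{\theta_a}{\dd f}$. The \emph{Riesz transform} $R_a$ is
the contraction on $L^2(X)$ which vanishes on $\ker S$ and satisfies
$\del_a=R_aS$. We write
$$
K_a:=R_a+R_a^*,\qquad T:=(1+S)^{-1},\qquad
\eps(X):=\max_a\|K_aST\|.
$$
\end{defn}

The operators $R_a$ are unchanged by rescaling. As $r\to0$, the
selfadjoint contractions $rS(1+rS)^{-1}$ tend strongly to zero, so
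their products with a fixed compact operator tend to zero in norm.
Therefore
\begin{equation}
\limsup_{r\to0}\eps(X^{(r)})\le\max_a\|K_a\|_\ess .
\label{eq:defect}
\end{equation}

\subsection{The fundamental class}

Let $\Hh=\bigoplus_j\Hh^j$ be the space of square integrable sections
of $\Lambda^\bullet T^*_\C X$. Suppose that $\dd$ is extended to a
Hilbert complex, that is, to closed densely defined operators
$\dd\colon\Hh^j\to\Hh^{j+1}$ with $\dd^2=0$. Then $\D:=\dd+\dd^*$ is
selfadjoint, and $\D^2$ preserves degrees and equals $\Delta$ on
$\Hh^0$ \cite{BruningL}. We call any such $\D$ a \emph{Hodge--de~Rham
operator} on~$X$, and put $F:=\D(1+\D^2)^{-1/2}$.

We identify $\Lambda^\bullet T^*_\C X$ with the field of Clifford
algebras in which $\xi^2=-|\xi|^2$ and $\xi^*=-\xi$ for real covectors
$\xi$. The involution preserves degrees. For a bounded form $w$, let
$w^\circ$ denote right Clifford multiplication by~$w$; its adjoint is
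$(w^*)^\circ$.

On a closed Lipschitz manifold we always take for $\dd$ the
distributional exterior derivative. Then $\D$ has compact resolvent,
and for Lipschitz $f$ the commutator $[\D,f]$ is left Clifford
multiplication by $\dd f$ \cite{Teleman,Hilsum}.

\begin{cond}[Fundamental class]
\label{cn:fund}
There is a frame $w_1,\dots,w_m$ for $\Lambda^\bullet T^*_\C X$ such
that each commutator $[F,w_j^\circ]$ is compact.
\end{cond}

\begin{rmk}
In \cite[Sections 4.2 and 4.3]{LRV} the Clifford algebra is a finite
projective hermitian module over the algebra of functions, and so it
has a frame. Let $\mathcal C$ be its norm closure. The fundamental
class is given by $(\Hh,F)$ as a Kasparov module over
$C(X)\otimes\mathcal C^\circ$, where an odd element $w$ acts, up to a
phase, by $w^\circ$ composed with the parity grading. Since $F$ is odd,
the graded commutators are compact exactly when the $[F,w^\circ]$ are.
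Condition~\ref{cn:fund} retains just these two features, and does not
even ask that the $w_j$ be continuous. Conversely, on a Lipschitz
manifold it makes $(\Hh,F)$ such a Kasparov module, with $\mathcal C$
the graded $C^*$-algebra generated by $C(X)$ and the~$w_j$.
\end{rmk}

\begin{lemma}
\label{lm:corner}
Let $w_1,\dots,w_m$ be a frame for $\L^\bullet T^*_\C X$, where we
abbreviate $\L=\Lambda$. The real and imaginary parts of their
components of degree one form a frame $\theta_1,\dots,\theta_{2m}$ for
$T^*X$. If Condition~\ref{cn:dim} holds, then
$\max_a\|K_a\|_\ess\le\max_j\|[F,w_j^\circ]\|_\ess$.
\end{lemma}

\begin{proof}
If $\theta=\theta'+i\theta''$ and $\xi$ is real, then
$|\pt{\theta}{\xi}|^2=\pt{\theta'}{\xi}^2+\pt{\theta''}{\xi}^2$. This
gives the first assertion.

Let $\Pi$ be the projector onto $\Hh^0$, on which
$F=\dd(1+\Delta)^{-1/2}$. For a bounded complex one-form $\theta$,
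define $V_\theta f:=\pt{\theta}{Ff}$ on~$\Hh^0$. Suppose that $\theta$
is the component of degree one of~$w$. For $f,g\in\Hh^0$,
$$
\ip{g}{Fw^\circ f}=\ip{Fg}{fw}=\ip{V_\theta g}{f},
$$
so $\Pi Fw^\circ\Pi=V_\theta^*$. The corresponding component of $w^*$
is $-\bar\theta$, and taking adjoints gives
$\Pi w^\circ F\Pi=-V_{\bar\theta}$. Hence
\begin{equation}
\Pi\,[F,w^\circ]\,\Pi
=(V_{\theta'}+V_{\theta'}^*)+i\,(V_{\theta''}+V_{\theta''}^*).
\label{eq:corner}
\end{equation}
The two brackets are the real and imaginary parts of the left side.
Finally, $V_{\theta_a}=R_aS(1+S^2)^{-1/2}$ differs from $R_a$ by a
compact operator.
\end{proof}

\section{Riesz transforms in the limit}
\label{sec:limits}

Fix $Q$, $\kappa$ and $N$. In this section and in
subsection~\ref{ssc:flat}, $(X_k,x_k)$ is a sequence of pointed
measurable Riemannian spaces which satisfy Condition~\ref{cn:dim},
carry frames with $N$ elements, and obey
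\begin{equation}
\diam X_k\to\infty,\qquad \eps(X_k)\to0 .
\label{eq:standing}
\end{equation}
We pass to subsequences freely, and omit the index $k$ from operators.

\subsection{The limit semigroup}

By Gromov's compactness theorem, we may regard the $X_k$ as closed
subsets of one proper metric space~$Z$, converging locally in Hausdorff
distance to a geodesic space $(Y,\rho)$, with $x_k\to y_0\in Y$. We may
assume that the measures converge weakly to a measure $\mu$ on~$Y$,
which is Ahlfors $Q$-regular at all scales.

By \eqref{eq:holder} and the bound on $\del p_t/\del t$, we may also
assume that the heat kernels converge, locally uniformly in $(t,x,y)$,
to a continuous symmetric kernel $p_t$ on~$Y$. It satisfies
\eqref{eq:gauss} for all $t>0$. The Gaussian upper bound lets the
identities $\int p_t(x,\cdot)\,d\mu=1$ and $P_sP_t=P_{s+t}$ pass to the
limit. So $p_t$ defines a semigroup $P_t$ which is strongly continuous
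on both $L^2(Y)$ and $C_0(Y)$, and \eqref{eq:nash} holds for all $t>0$.
We again write $P_t=e^{-t\Delta}$, $S=\Delta^{1/2}$ and $T=(1+S)^{-1}$.
Letting $t\to\infty$ in \eqref{eq:nash} shows that $\ker S=0$
on~$L^2(Y)$.

Weak and strong convergence of $f_k\in L^2(X_k)$ to $f\in L^2(Y)$ are
explained in Appendix~\ref{app:conv}. A sequence is \emph{tight} if its
$L^2$ norms outside $B(x_k,\ell)$ tend to zero as $\ell\to\infty$,
uniformly in~$k$. It has \emph{bounded energy} if $\|f_k\|+\|Sf_k\|$ is
bounded. We call it \emph{smoothed} if $f_k=P_su_k$ with $s>0$ fixed
and $u_k$ strongly convergent. The limits of smoothed sequences make up
the space
$$
\Pp:=\bigcup_{s>0}P_sL^2(Y),
$$
which is dense in both $L^2(Y)$ and $C_0(Y)$.

By Lemma~\ref{lm:conv}, a smoothed sequence $f_k$ is uniformly bounded,
has bounded energy, and converges both strongly and locally uniformly.
Moreover, \emph{$|\dd f_k|$ is tight}. Indeed, let $\chi_\ell$ be the
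cutoff $\min\{1,(\ell+1-\rho(x_k,\cdot))_+\}$. Testing $\Delta f_k$
against $(1-\chi_\ell)^2f_k$ gives
$$
\int(1-\chi_\ell)^2|\dd f_k|^2\,d\mu
\le\bigl(\|\Delta f_k\|+2\|Sf_k\|\bigr)\,
\|f_k\|_{L^2(X_k\setminus B(x_k,\ell))}.
$$

\subsection{Integration by parts}

The vector fields $\del_a$ are merely measurable, and we know nothing
about their divergence. The next lemma extracts this information from
the Riesz transforms.

\begin{lemma}
\label{lm:div}
If $h_k$ has bounded energy and is supported in $B(x_k,\ell)$ for a
fixed~$\ell$, then $\int\del_ah_k\,d\mu\to0$.
\end{lemma}

\begin{proof}
Fix $L\ge8\ell$. For large $k$, choose $y_k$ with $\rho(x_k,y_k)=L$,
and put $w_k:=(L/4-\rho(y_k,\cdot))_+$. Distances between
$B(x_k,\ell)$ and $\supp w_k$ lie between $L/2$ and $2L$, and
\begin{equation}
C^{-1}L^{Q+1}\le\int w_k\,d\mu\le CL^{Q+1},\qquad
\|\del_aw_k\|_{L^1}\le CL^Q .
\label{eq:bump}
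\end{equation}
Since $\del_a=R_aS$ and $Sw_k=ST(1+S)w_k$, we have
\begin{equation}
\ip{\del_ah_k}{Sw_k}+\ip{Sh_k}{\del_aw_k}=\ip{Sh_k}{K_aSw_k}
\longrightarrow0
\label{eq:far}
\end{equation}
by \eqref{eq:standing}. We estimate the two terms on the left.

For $f\in\F$, the spectral theorem gives
$Sf=(4\pi)^{-1/2}\int_0^\infty(f-P_tf)\,t^{-3/2}\,dt$. At almost every
point $x$ off the support of~$f$, this reads
$$
Sf(x)=-\int J(x,y)f(y)\,d\mu(y),\qquad
J(x,y):=(4\pi)^{-1/2}\int_0^\infty p_t(x,y)\,t^{-3/2}\,dt .
$$
Let $x\in B(x_k,\ell)$ and $y\in\supp w_k$. For large~$k$,
\begin{equation}
C^{-1}L^{-Q-1}\le J(x,y)\le CL^{-Q-1},\qquad
|J(x,y)-J(x_k,y)|\le C(\ell/L)^\alpha L^{-Q-1}.
\label{eq:jump}
\end{equation}
The first estimate comes from \eqref{eq:gauss}. For the second, use
\eqref{eq:holder} when $t\ge\ell^2$ and \eqref{eq:gauss} when
$t<\ell^2$. In both, the times $t>(\diam X_k)^2$ contribute at most
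$C(\diam X_k)^{-Q-1}$, which tends to zero.

Put $m_k:=\int J(x_k,y)w_k(y)\,d\mu(y)$. By \eqref{eq:bump} and
\eqref{eq:jump}, $m_k\ge C^{-1}$, and
$|Sw_k+m_k|\le C(\ell/L)^\alpha$ on $B(x_k,\ell)$. Likewise
$|Sh_k|\le CL^{-Q-1}\|h_k\|_{L^1}$ on $\supp w_k$. Inserting these
bounds in \eqref{eq:far}, we get
$$
\limsup_k\Bigl|\int\del_ah_k\,d\mu\Bigr|
\le C\sup_k\Bigl((\ell/L)^\alpha\|\del_ah_k\|_{L^1}
+L^{-1}\|h_k\|_{L^1}\Bigr).
$$
The $L^1$ norms are bounded, and $L$ is arbitrarily large.
\end{proof}

\begin{lemma}
\label{lm:parts}
If $f_k$ is smoothed and $g_k$ has bounded energy, then
$$
\beta(f_k,g_k):=\ip{\del_af_k}{g_k}+\ip{f_k}{\del_ag_k}
\longrightarrow0 .
$$
\end{lemma}

\begin{proof}
Write $g_k=g_k'+g_k''$, where $g_k'$ is the truncation of $g_k$ at the
levels $\pm M$. For fixed $\ell$ and $M$, the product
$\chi_\ell f_kg_k'$ has bounded energy. So
$\beta(\chi_\ell f_k,g_k')\to0$, by the Leibniz rule and
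Lemma~\ref{lm:div}. Because $f_k$ and $|\dd f_k|$ are tight,
$\beta((1-\chi_\ell)f_k,g_k')$ tends to zero as $\ell\to\infty$,
uniformly in $k$ and~$M$.

Both $g_k''$ and $\dd g_k''$ vanish outside $\{|g_k|>M\}$, a set of
measure at most $\|g_k\|^2/M^2$. Hence
$$
|\beta(f_k,g_k'')|\le\|Sf_k\|\,\|g_k''\|
+M^{-1}\|f_k\|_\infty\|g_k\|\,\|Sg_k\| .
$$
Also $\|g_k''\|_{L^1}\le\|g_k\|^2/M$, so \eqref{eq:nash} gives
$\|g_k''\|\le\sqrt t\,\|Sg_k\|+Ct^{-Q/4}\|g_k\|^2/M$ for $t\le1$. Thus
$\beta(f_k,g_k'')$ tends to zero as $M\to\infty$, uniformly in~$k$.
\end{proof}

\subsection{Strong convergence}

It matters that $g_k$ in Lemma~\ref{lm:parts} is an arbitrary sequence
of bounded energy. This is what prevents the $\del_af_k$ from
oscillating.

\begin{prop}
\label{pr:riesz}
There are skewadjoint contractions $R_a$ on $L^2(Y)$, commuting with
$T$ and satisfying $\sum_aR_a^2=-1$, such that $R_au_k\to R_au$
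strongly whenever $u_k\to u$ strongly.
\end{prop}

\begin{proof}
A diagonal argument yields contractions $R_a$ on $L^2(Y)$ such that
$R_au_k\to R_au$ \emph{weakly} whenever $u_k\to u$ strongly. We use the
density principle of Appendix~\ref{app:conv} four times.

First, $ST=1-T$ has dense range in $L^2(Y)$. So \eqref{eq:standing}
implies that $\|K_au_k\|\to0$ for every strongly convergent
sequence~$u_k$. In particular the limit operator $R_a$ is skewadjoint.

Second, let $f_k$ be smoothed and let $v_k$ be any bounded sequence.
Then $g_k:=Tv_k$ has bounded energy. Since $\|K_af_k\|\to0$,
Lemma~\ref{lm:parts} says that
$\ip{R_aSf_k}{g_k}-\ip{R_af_k}{Sg_k}\to0$. Adding $\ip{R_af_k}{g_k}$ to
both terms, we find
$$
\ip{TR_a(1+S)f_k-R_af_k}{v_k}\longrightarrow0 .
$$
As $v_k$ is arbitrary, $\|[T,R_a](1+S)f_k\|\to0$. The sequence
$(1+S)f_k$ converges strongly, and $(1+S)\Pp$ is dense. Therefore
\begin{equation}
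\|[T,R_a]\,u_k\|\to0\quad\text{for every strongly convergent }u_k .
\label{eq:commute}
\end{equation}

Third, $R_aSf_k=\del_af_k$ is tight when $f_k$ is smoothed, and $S\Pp$
is dense. So $R_au_k$ is tight for every strongly convergent~$u_k$.

Fourth, for such $u_k$ the sequence $R_aTu_k$ is tight, and by
\eqref{eq:commute} it differs by $o(1)$ from $TR_au_k$, which has
bounded energy. By Lemma~\ref{lm:conv}(c), it converges strongly. Since
$T$ has dense range, $R_a$ preserves strong convergence.

Now \eqref{eq:commute} gives $[T,R_a]=0$ on $L^2(Y)$. The frame
identity $\sum_a\|R_aSTu_k\|^2=\|STu_k\|^2$ passes to the limit, whence
$\sum_aR_a^*R_a=1$.
\end{proof}

On $L^2(Y)$ we can now define $\del_a:=SR_a$, on its natural domain. By
the spectral theorem it is skewadjoint, and the unitaries
$U^a_t:=e^{t\del_a}$ commute with~$S$. Both $\del_a$ and $U^a_t$
preserve~$\Pp$. The relation $f=-\sum_aR_a^2f$ shows that
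\begin{equation}
\Dom S=\bigcap_a\Dom\del_a,\qquad
\ip{Sf}{Sg}=\sum_a\ip{\del_af}{\del_ag}.
\label{eq:squares}
\end{equation}

\begin{corl}
\label{cr:leibniz}
For $f,g,h\in\Pp$,
$\int\bigl((\del_af)gh+f(\del_ag)h+fg(\del_ah)\bigr)\,d\mu=0$.
\end{corl}

\begin{proof}
Choose smoothed sequences converging to $f$, $g$ and~$h$. Apply
Lemma~\ref{lm:parts} to $f_k$ and $g_kh_k$, and expand by the Leibniz
rule on~$X_k$. Each term converges, since $\del_af_k=R_aSf_k\to\del_af$
strongly and $g_kh_k\to gh$ weakly, and likewise for the other two.
\end{proof}

\section{Manifold structures}
\label{sec:manifold}

\subsection{The limit is Euclidean}
\label{ssc:flat}

Let $G$ be the group of homeomorphisms of $Y$ which preserve $\mu$ and
all the kernels~$p_t$. Letting $t\to0$ in \eqref{eq:gauss} shows that
$\rho(gx,gy)\le C\rho(x,y)$ for $g\in G$. Hence
$\rho'(x,y):=\sup_{g\in G}\rho(gx,gy)$ is a proper metric comparable
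to~$\rho$, and $G$ is a closed subgroup of its isometry group. In
particular, the orbits of $G$ are closed.

\begin{lemma}
\label{lm:flows}
There are continuous one-parameter subgroups $\phi^a_t$ of $G$ such
that $U^a_tf=f\circ\phi^a_t$. The group $G$ acts transitively on~$Y$.
\end{lemma}

\begin{proof}
We drop the index~$a$. For $f=P_su\in\Pp$, the formula
$U_tf=P_{s/2}U_tP_{s/2}u$ shows that $t\mapsto U_tf$ is continuously
differentiable in both $L^2(Y)$ and $C_0(Y)$. By
Corollary~\ref{cr:leibniz}, $\int(U_tf)(U_tg)(U_th)\,d\mu$ is
independent of~$t$, for $f,g,h\in\Pp$. Since $U_t$ is unitary and $\Pp$
is dense, this means that $U_t(fg)=(U_tf)(U_tg)$.

Thus conjugation by $U_t$ sends multiplication by $f\in\Pp$ to
multiplication by $U_tf$. It therefore defines a strongly continuous
group of automorphisms of $C_0(Y)$, which comes from a continuous flow
$\phi_t$. Every compactly supported continuous function is a product
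$\psi f$ with $\psi\in C_0(Y)$ and $0<f\in\Pp$, and
$U_t(\psi f)=(\psi f)\circ\phi_t$. So $\phi_t$ preserves $\mu$ and
implements~$U_t$. It preserves the heat kernels because $U_t$ commutes
with every~$P_s$.

Let $\psi:=\min\{1,\rho'(\cdot,Gy_0)\}$. This function is
$G$-invariant, so multiplication by $\psi$ commutes with each $U^a_t$,
and hence with each~$\del_a$. By \eqref{eq:squares} it commutes with
$\Delta$, and so $(\psi(x)-\psi(y))\,p_t(x,y)=0$. As $p_t>0$, we get
$\psi=0$. The closed orbit $Gy_0$ is all of~$Y$.
\end{proof}

\begin{prop}
\label{pr:flat}
The number $Q$ is an integer~$n$, and $Y$ can be identified with $\R^n$
so that, for some $c>0$,
$$
p_t(x,y)=c\,t^{-n/2}e^{-|x-y|^2/4t},\qquad
C^{-1}\rho(x,y)\le|x-y|\le C\rho(x,y).
$$
The flows $\phi^a_t$ are generated by Killing fields $\xi_a$ with
$\sum_a(\xi_af)^2=|\nabla f|^2$.
\end{prop}

\begin{proof}
The space $(Y,\rho')$ is connected, locally connected and locally
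compact. It has finite Hausdorff dimension, hence finite topological
dimension, and its isometry group is transitive. By the
Gleason--Montgomery--Zippin theorem, the isometry group of such a space
is a Lie group \cite{MZ,LeDonne}. So $G$ is a Lie group, and $Y$ is a
smooth homogeneous space of~$G$. The invariant measure $\mu$ is a
smooth density, and each $\phi^a_t$ is generated by a smooth vector
field~$\xi_a$. On $C_c^\infty(Y)$ we have $\del_a=\xi_a$, and then
\eqref{eq:squares} gives $\Delta=-\sum_a\xi_a^2$.

The operator $\Delta$ commutes with $G$, so its symbol
$\sum_a\xi_a\otimes\xi_a$ is $G$-invariant. The span $\mathcal V$ of
the $\xi_a$ is therefore an invariant distribution, of constant rank.
The flows of the $\xi_a$ preserve $\mathcal V$, so it is involutive.

Suppose that $\mathcal V\ne TY$. By the Frobenius theorem there is a
local coordinate $z$ with $\xi_az=0$ for all~$a$. Take a nonzero
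$\chi\in C_c^\infty$ supported in its domain, and put
$f_\lambda:=e^{i\lambda z}\chi$. Then $\|Sf_\lambda\|=\|S\chi\|$, while
$\|P_tf_\lambda\|\to0$ as $\lambda\to\infty$, by the Riemann--Lebesgue
lemma and \eqref{eq:gauss}. Now \eqref{eq:nash} gives
$\|\chi\|\le\sqrt t\,\|S\chi\|$ for every $t>0$, which is absurd.

So the symbol defines a $G$-invariant Riemannian metric on~$Y$. This
metric is complete, the $\xi_a$ are Killing fields, and $\mu$ is a
constant multiple of the volume. Hence $\mathcal L:=\sum_a\xi_a^2$ is
the Laplace--Beltrami operator. It is essentially selfadjoint on
$C_c^\infty(Y)$, so $P_t$ is the Riemannian heat semigroup. Since
$|\nabla f|^2=\sum_a(\xi_af)^2$ and $\mathcal L$ commutes with
each~$\xi_a$,
$$
\tfrac12\mathcal L|\nabla f|^2-\pt{\nabla f}{\nabla\mathcal Lf}
=\sum_a|\nabla\xi_af|^2\ge0 .
$$
By Bochner's formula, the left side equals
$|\nabla^2f|^2+\mathrm{Ric}(\nabla f,\nabla f)$. At any one point we
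can prescribe $\nabla f$ and make $\nabla^2f$ vanish, so
$\mathrm{Ric}\ge0$.

A homogeneous manifold with $\mathrm{Ric}\ge0$ is isometric to
$\R^n\times Y'$ with $Y'$ compact and connected, by the splitting
theorem~\cite{CheegerG}. Its heat kernel on the diagonal is comparable
to $t^{-(n+\dim Y')/2}$ for small~$t$, and to $t^{-n/2}$ for large~$t$.
By \eqref{eq:gauss} it is comparable to $t^{-Q/2}$ for all~$t$. So
$Q=n$ and $Y'$ is a point. The comparison of the two distances follows
on letting $t\to0$ in~\eqref{eq:gauss}.
\end{proof}

\subsection{A Reifenberg flat metric}

We have not shown that $\rho$ tends to the Euclidean distance, only
that the heat kernels tend to the Euclidean one. So we measure
distances by the heat kernel instead. On a space satisfying
Condition~\ref{cn:dim}, put $\delta(x,x):=0$, and for $x\ne y$ define
$\delta(x,y)\ge0$ by
$$
\delta(x,y)^2:=-4t\log\frac{p_t(x,y)}{\sqrt{p_t(x,x)\,p_t(y,y)}},
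\qquad t=\rho(x,y)^2 .
$$
This function is symmetric, and rescaling to $X^{(r)}$ divides it
by~$r$. By \eqref{eq:gauss}, $\delta\le C\rho$. Fix a constant
$C_1\ge1$ which serves both in this inequality and in
Proposition~\ref{pr:flat}, and put $C_2:=2C_1$.

\begin{corl}
\label{cr:charts}
Given $\eta>0$, there is $\eps_1=\eps_1(Q,\kappa,N,\eta)>0$ with the
following property. Suppose that $X$ satisfies Condition~\ref{cn:dim},
has a frame with $N$ elements, and obeys $\diam X\ge1/\eps_1$ and
$\eps(X)\le\eps_1$. Then $Q$ is an integer~$n$. For each $x\in X$ there
is a map $u\colon B(x,2C_2)\to\R^n$, with $u(x)=0$, such that:
\begin{enumerate}
\item[\textup{(a)}]
$\bigl|\,|u(y)-u(z)|-\delta(y,z)\bigr|\le\eta$ and
$\delta(y,z)\ge\rho(y,z)/C_1-\eta$ for all $y,z\in B(x,2C_2)$;
\item[\textup{(b)}]
every point of the unit ball of $\R^n$ is within $\eta$ of the image
of~$u$.
\end{enumerate}
\end{corl}

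\begin{proof}
Otherwise there is a sequence of counterexamples $(X_k,x_k)$ satisfying
\eqref{eq:standing}. Identify its limit $Y$ with $\R^n$ by
Proposition~\ref{pr:flat}, with $y_0$ as origin. Let $u_k$ send $x_k$
to $y_0$, and every other point of $B(x_k,2C_2)$ to a nearest point
of~$Y$ in~$Z$. If $y_k\to y$ and $z_k\to z$, then
$\delta(y_k,z_k)\to|y-z|$. This follows from the convergence of the
heat kernels when $y\ne z$, and from $\delta\le C_1\rho$ when $y=z$. By
compactness, (a) holds for large~$k$. So does~(b), since the Euclidean
unit ball lies within $\rho$-distance $C_1$ of~$y_0$.
\end{proof}

The function $\delta$ need not satisfy the triangle inequality. We
repair this by the chain construction familiar from metrisation
theory~\cite{Frink}.

\begin{prop}
\label{pr:reifenberg}
Given $0<\omega<1/10$, there is $\eps_2=\eps_2(Q,\kappa,N,\omega)>0$
with the following property. Suppose that $X$ satisfies
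Condition~\ref{cn:dim}, and has a frame of $N$ elements with
$\max_a\|K_a\|_\ess<\eps_2$. Then $Q$ is an integer~$n$, and there is a
metric $\sigma$ on~$X$, comparable to a power of~$\rho$, such that
$$
d_{GH}\bigl(B_\sigma(x,s),\,B_{\R^n}(0,s)\bigr)\le5\omega s
$$
for all sufficiently small $s$, uniformly in $x\in X$.
\end{prop}

\begin{proof}
Choose $\gamma\in(0,1)$ with $|t^\gamma-t|\le\omega/3$ on $[0,4]$, and
put $\tau:=\omega/12$. Then choose $\lambda\in(0,1)$ and
$\eta\in(0,1/C_2)$, in that order, such that
$$
C_2^2\lambda^{1-\gamma}\le\tau/2,\qquad (2/\lambda+2)\,\eta\le\tau/2 .
$$
Let $\eps_2$ be the $\eps_1$ of Corollary~\ref{cr:charts}. By
\eqref{eq:defect}, that corollary applies to $X^{(r)}$ for all $r$ up
to some $r_0>0$.

Taking $r=\rho(y,z)$ in (a) shows that $\delta(y,z)\ge\rho(y,z)/C_2$
when $\rho(y,z)\le r_0$. We redefine $\delta$ to equal $\rho$ on all
other pairs. Then $\rho/C_2\le\delta\le C_2\rho$ everywhere, and the
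corollary still applies to $X^{(r)}$ for $r\le r_1:=r_0/4C_2$. Put
$$
\sigma(x,y):=\inf\sum_i\delta(z_i,z_{i+1})^\gamma,
$$
the infimum being over finite chains from $x$ to~$y$. Since
$\rho^\gamma$ is a metric,
$(\rho/C_2)^\gamma\le\sigma\le\delta^\gamma$. So $\sigma$ is a metric
comparable to~$\rho^\gamma$. We claim that
\begin{equation}
\sigma(x,y)\ge(1-\tau)^\gamma\,\delta(x,y)^\gamma
\quad\text{if }\delta(x,y)\le r_1 .
\label{eq:chain}
\end{equation}

Rescale so that $\delta(x,y)=1$, and let $u$ be the map of the
corollary, centred at~$x$. We need only consider chains whose steps
$\delta_i:=\delta(z_i,z_{i+1})$ satisfy $\sum\delta_i^\gamma\le1$. Then
$\sum\delta_i\le1$, so the chain stays in $B(x,2C_2)$. Call a step
short if $\delta_i<\lambda$, and long otherwise. There are at most
$1/\lambda$ long steps, and hence at most $1/\lambda+1$ maximal runs of
short steps. The short steps add up to at most $\lambda^{1-\gamma}$. By
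comparison with~$\rho$, the value of $\delta$ at the two ends of a run
is at most $C_2^2$ times the sum of its steps. Apply (a) to each long
step and to the ends of each run, to get
$$
1-\eta\le|u(x)-u(y)|
\le\sum_i\delta_i+C_2^2\lambda^{1-\gamma}+(2/\lambda+1)\,\eta .
$$
Thus $\sum\delta_i\ge1-\tau$, and
$\sum\delta_i^\gamma\ge(\sum\delta_i)^\gamma\ge(1-\tau)^\gamma$. This
proves \eqref{eq:chain}.

Finally let $s=r^\gamma$ with $r\le r_1/4C_2^2$, and rescale so that
$r=s=1$. Then \eqref{eq:chain} applies to all pairs in $B(x,2C_2)$,
a ball which contains $B_\sigma(x,1)$. For $y,z\in B_\sigma(x,1)$ we
have $\delta(x,y),\delta(x,z)\le1/(1-\tau)$, and so $\delta(y,z)\le4$
by~(a). Hence
$$
\bigl|\,\sigma(y,z)-|u(y)-u(z)|\,\bigr|
\le4\tau+\omega/3+\eta\le\omega .
$$
In particular, $u$ maps $B_\sigma(x,1)$ into the closed ball of radius
$1+\omega$. If $|v|\le1-3\eta$, then (b) gives a point $y$ with
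$|u(y)-v|\le\eta$. By~(a), $\delta(x,y)<1$, so $y\in B_\sigma(x,1)$.
Thus $u$ distorts distances on $B_\sigma(x,1)$ by at most $\omega$, and
the image of this ball is within Hausdorff distance $4\omega$ of the
unit ball.
\end{proof}

\section{The main theorems: the fundamental class and smoothability}
\label{sec:main}

We can now give precise forms of (B), (A) and~(C), in that order.

\begin{thm}
\label{th:recon}
For all $Q$, $\kappa$ and $N$ there is $\eps_0>0$ with the following
property. Let $X$ be a measurable Riemannian space satisfying
Condition~\ref{cn:dim}, with a frame of $N$ elements for $T^*X$ whose
Riesz transforms satisfy
$$
\max_a\|R_a+R_a^*\|_\ess<\eps_0 .
$$
Then $Q$ is an integer, and $X$ is homeomorphic to a closed smooth
manifold of dimension~$Q$. In particular, this conclusion holds
whenever $X$ satisfies Condition~\ref{cn:dim} and some Hodge--de~Rham
operator on $X$ satisfies Condition~\ref{cn:fund}.
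\end{thm}

\begin{thm}
\label{th:smooth}
A closed topological manifold $M$ is smoothable if and only if it has a
Lipschitz structure and a measurable metric whose Hodge--de~Rham
operator satisfies Condition~\ref{cn:fund}. If $\dim M\ne4$, the
Lipschitz structure may be prescribed arbitrarily.
\end{thm}

For the third theorem we recall Sullivan's notion~\cite{Sullivan95}.

\begin{defn}
A \emph{cotangent structure} on a closed Lipschitz manifold $M$ is a
Lipschitz Euclidean vector bundle $E$, with a measurable bundle
isomorphism $E\to T^*M$ that is bounded and has bounded inverse. We
require that Lipschitz sections of $E$ become one-forms with bounded
exterior derivative, and that a Lipschitz basis of $E$ over a connected
chart have the same orientation almost everywhere. We give $M$ the
measurable metric induced by~$E$.

Let $V\ne0$ be a Lipschitz hermitian bundle with a Lipschitz Clifford
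action $c$ of~$E$ by skewadjoint endomorphisms. A \emph{Dirac operator}
on $V$ is a symmetric operator $\D_V$ on $L^2(M,V)$, with domain the
Lipschitz sections $\Lip(V)$, which takes values in bounded sections
and satisfies $[\D_V,f]=c(\dd f)$ for Lipschitz~$f$.
\end{defn}

\begin{thm}
\label{th:dirac}
Let $M$ be a closed Lipschitz manifold with a cotangent structure. If
some Dirac operator for this structure is essentially selfadjoint, then
Condition~\ref{cn:fund} holds, and $M$ is smoothable.
\end{thm}

Conversely, on a closed smooth manifold every symmetric Dirac-type
operator with smooth coefficients is an essentially selfadjoint Dirac
operator in this sense.

\subsection{Proof of Theorem \ref{th:recon}}

We use the intrinsic Reifenberg theorem \cite[Appendix~1]{CheegerC}:
for each $n$ there is $\omega_n>0$ such that a compact connected metric
space is homeomorphic to a closed smooth $n$-manifold, provided that
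for all $s$ below some $s_0>0$, every ball of radius $s$ is within
Gromov--Hausdorff distance $\omega_ns$ of a Euclidean $n$-ball of
radius~$s$.

If $Q$ is not an integer, Proposition~\ref{pr:reifenberg} shows that
the hypothesis cannot be met for small~$\eps_0$. If $Q=n$, apply that
proposition with $5\omega<\omega_n$, and then apply the Reifenberg
theorem to $(X,\sigma)$. The metrics $\sigma$ and $\rho$ define the
same topology. The last assertion follows from Lemma~\ref{lm:corner}.
\qed

\subsection{Proof of Theorem \ref{th:smooth}}

If Condition~\ref{cn:fund} holds, then $M$ is smoothable by
Example~\ref{eg:lip} and Theorem~\ref{th:recon}.

Conversely, take a smooth structure, a smooth metric, and a smooth
frame $w_j$ for $\Lambda^\bullet T^*_\C M$. Then $F$ is a
pseudodifferential operator of order zero, whose principal symbol is
left Clifford multiplication by $i\xi/|\xi|$. This symbol commutes with
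right multiplication, so each $[F,w_j^\circ]$ has order $-1$ and is
compact.

If $\dim M\ne4$, any two Lipschitz structures on $M$ are related by a
bi-Lipschitz homeomorphism~\cite{Sullivan79}. Such a map carries
measurable metrics, Hodge--de~Rham operators and frames from one
structure to the other.
\qed

\subsection{Proof of Theorem \ref{th:dirac}}

Every Lipschitz hermitian bundle has a Lipschitz frame $v_j$, obtained
from a partition of unity. If an operator $B$ on Lipschitz sections
commutes with Lipschitz functions and takes values in bounded sections,
then $B\psi=\sum_j\pt{v_j}{\psi}Bv_j$, so $B$ is bounded on~$L^2$. We
use this counterpart of the boundedness criterion in
\cite[Section~2]{LRV} three times.

Bounded forms with bounded exterior derivative make up an algebra. It
contains every Lipschitz section of $\Lambda^\bullet E_\C$, and locally
the Hodge dual of such a section is again one, by the condition on
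orientations. So $\Lip(\Lambda^\bullet E_\C)$ lies in $\Dom\D$, and
$\D$ maps it to bounded forms. We show that it is a core for~$\D$.

Let $V^-$ be $V$ with the action $-c$ and the operator $-\D_V$. On
$V\oplus V^-$, every Clifford monomial of positive degree in an
orthonormal basis has trace zero: the odd ones cancel, and the even
ones are commutators. So if $v_1,\dots,v_m$ is a Lipschitz frame for
$V\oplus V^-$, the map
$$
I\colon\Lambda^\bullet E_\C\to W:=(V\oplus V^-)^m,\qquad
Iw:=(2\rank V)^{-1/2}\bigl(c(w)v_j\bigr)_j
$$
is a Lipschitz isometric embedding of left Clifford modules. The direct
sum $\D_W$ of the Dirac operators is essentially selfadjoint on
$\Lip(W)$.

The projector $q:=II^*$ commutes with Clifford multiplication. So
$[\D_W,q]$ commutes with Lipschitz functions, and is bounded. Thus
$\D_W$ differs from $q\D_Wq\oplus(1-q)\D_W(1-q)$ by a bounded symmetric
operator, and $I^*\D_WI$ is essentially selfadjoint on
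$\Lip(\Lambda^\bullet E_\C)$. On this domain $I^*\D_WI-\D$ commutes
with Lipschitz functions, so it too is bounded. Hence the domain is a
core for~$\D$.

Let $w$ be a Lipschitz section of $\Lambda^\bullet E_\C$. Then
$w^\circ$ preserves the core. Since left and right multiplications
commute, $[\D,w^\circ]$ commutes with Lipschitz functions, and is
bounded. As $\D$ has compact resolvent, $[F,w^\circ]$ is
compact~\cite{BaajJ}. Letting $w$ run through a Lipschitz frame gives
Condition~\ref{cn:fund}, and Theorem~\ref{th:smooth} applies.
\qed

\subsection{The role of the hypotheses}

\begin{eg}
\label{eg:milnor}
Let $M$ be the closed piecewise linear $8$-manifold obtained by coning
off the boundary of the $E_8$ plumbing. It is $3$-connected and has
signature~$8$. It is not smoothable, since its rational class $p_1$
vanishes and the signature theorem would give $p_2[M]=360/7$. Its
homology lies in even degrees, so it is $K$-orientable, and $C(M)$
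satisfies Poincar\'e duality in $K$-theory. Every measurable metric on
$M$ gives a Hodge--de~Rham spectral triple. Yet by
Theorem~\ref{th:smooth}, none of these triples has a fundamental class.
In particular, the construction of \cite[Theorem~5.2]{LRV}, which
starts from that class, cannot be carried out on~$M$. The obstruction
lies in the operator~$F$, and is not detected by abstract Poincar\'e
duality.
\end{eg}

\begin{eg}
Essential selfadjointness cannot be omitted from
Theorem~\ref{th:dirac}. By Alexander's theorem~\cite{Alexander}, every
closed oriented piecewise linear $n$-manifold is a branched cover of
the sphere $\mathbb S^n$, by a map which preserves orientation and is
bi-Lipschitz on each simplex. The cotangent bundle, spinor bundle and
Dirac operator of the sphere pull back to a cotangent structure with a
Dirac operator. On the manifold of Example~\ref{eg:milnor}, this
operator is symmetric but cannot be essentially selfadjoint.
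\end{eg}

\begin{eg}
The Poincar\'e inequality cannot be omitted from
Theorem~\ref{th:recon}. Glue two round $n$-spheres at a point, with
$n\ge2$. Points have zero capacity, so the direct sum of the two
Dirichlet forms is regular on the resulting space. This space is
Ahlfors regular and satisfies Condition~\ref{cn:fund}, but it is not a
manifold.
\end{eg}

\appendix

\section{Appendix on convergence in varying $L^2$ spaces}
\label{app:conv}

We keep the setting of Section~\ref{sec:limits}, and write $\mu_k$ for
the measure of~$X_k$. The following notions are those of Kuwae and
Shioya~\cite{KuwaeS}. A sequence $f_k\in L^2(X_k)$ converges
\emph{weakly} to $f\in L^2(Y)$ if it is bounded and
$\int f_k\varphi\,d\mu_k\to\int f\varphi\,d\mu$ for all
$\varphi\in C_c(Z)$. It converges \emph{strongly} if in addition
$\|f_k\|\to\|f\|$.

Bounded sequences have weakly convergent subsequences, norms are lower
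semicontinuous under weak convergence, and every $f$ is a strong limit.
If $f_k\to f$ strongly, then $\|f_k-\varphi\|\to\|f-\varphi\|$ for
$\varphi\in C_c(Z)$. Approximating $f$ by such functions shows that
$f_k$ is tight, and that $\ip{f_k}{g_k}\to\ip{f}{g}$ whenever
$g_k\to g$ weakly. If both sequences converge strongly, then
$\|f_k-g_k\|\to\|f-g\|$.

The last fact yields a \emph{density principle}. Let $A_k$ be uniformly
bounded operators on $L^2(X_k)$. Suppose we wish to show, for every
strongly convergent $f_k$, that $A_kf_k$ tends to zero in norm, or is
tight, or converges strongly. It is enough to do so for one sequence
converging to each $f$ in a dense subset of $L^2(Y)$.

We say that $f_k\to f$ \emph{locally uniformly} if $f$ is continuous
and $f_k(z_k)\to f(z)$ whenever $z_k\in X_k$ tends to $z\in Y$. For
sequences bounded in $L^2$, this implies weak convergence.

\begin{lemma}
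\label{lm:conv}
Let $u_k\to u$ weakly.
\begin{enumerate}
\item[\textup{(a)}]
For each $t>0$, the functions $P_tu_k$ are uniformly bounded, and
converge locally uniformly to~$P_tu$.
\item[\textup{(b)}]
If $u_k\to u$ strongly and $\varphi\in C_0[0,\infty)$, then
$\varphi(S)u_k\to\varphi(S)u$ strongly.
\item[\textup{(c)}]
If $u_k$ is tight and has bounded energy, then $u_k\to u$ strongly.
\end{enumerate}
\end{lemma}

\begin{proof}
Ad~(a): The uniform bound is \eqref{eq:nash}. If $z_k\to z$, then
$p_t(z_k,\cdot)\to p_t(z,\cdot)$ locally uniformly, and the squared
norms $p_{2t}(z_k,z_k)$ converge to $p_{2t}(z,z)$. So this convergence
is strong, and we may pair it with~$u_k$.

Ad~(b): By (a), $P_tu_k\to P_tu$ weakly. Moreover
$\|P_tu_k\|^2=\ip{u_k}{P_{2t}u_k}\to\|P_tu\|^2$. This proves the claim
for $\varphi(\lambda)=e^{-t\lambda^2}$, and these functions span a
dense subspace of $C_0[0,\infty)$.

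Ad~(c): Let $\chi\in C_c(Z)$ with $0\le\chi\le1$. By \eqref{eq:nash},
$\ip{u_k}{\chi u_k}=\ip{u_k}{\chi P_tu_k}+O(\sqrt t)$ uniformly in~$k$.
By~(a), $\chi P_tu_k\to\chi P_tu$ strongly. Letting $k\to\infty$ and
then $t\to0$ gives $\ip{u_k}{\chi u_k}\to\ip{u}{\chi u}$. Tightness now
gives $\|u_k\|\to\|u\|$.
\end{proof}

\end{document}
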